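\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{corA}{Corollary A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\cx{{\mathbb C}}
\def\E{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\O{{\mathcal O}}
\def\M{{\mathcal M}}
\def\CM{\overline{\mathcal M}}
\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cR{{\mathcal R}}
\def\fC{{\mathfrak C}}

\begin{document}

\title{\bf Local GW Classes of Elliptic Multiple Fibers\\ in All Genera}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a closed formula for the local Gromov-Witten classes of an elliptic multiple fiber, for every multiplicity, genus and degree and for arbitrary insertions. It determines the full descendant GW theory of minimal elliptic surfaces with $p_g>0$ and implies the Virasoro conjecture for them.
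\end{abstract}

\vspace{1cm}

Let $\pi:X\to C$ be a relatively minimal projective elliptic surface whose multiple fibers $m_1F_{m_1},\dots,m_lF_{m_l}$ have smooth reductions $F_{m_k}$ (for $p_g>0$, Remark~\ref{deform} removes this assumption). Kodaira's canonical bundle formula (cf. \cite{BHPV}) provides a meromorphic 2-form $\alpha$ on $X$ with divisor
\begin{equation}\label{div}
\sum_i n_iF^i+\sum_k(m_k-1)F_{m_k},\qquad \sum_i n_i=c_\pi:=\chi(\O_X)-2\chi(\O_C),
\end{equation}
where the $F^i$ are regular fibers.

Lee and Parker \cite{LP} and Kiem and Li \cite{KL1} showed that a 2-form concentrates GW theory on its divisor. We use the algebraic construction of \cite{KL1}. It expresses the GW class
$$
GW_{g,n}(X,A):H^*(X^n)\to H^*(\CM_{g,n})
$$
of any $A\ne0$ with $\pi_*A=0$ as a sum of local classes of the fibers in (\ref{div}). When $p_g>0$, no other nonzero $A$ contributes. If $F_m$ is the smooth reduction of a fiber of multiplicity $m\geq1$ and $\alpha$ has order $r-1$ along it, we write its local class of degree $d$ as
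$$
GW^{loc}_{g,n}(F_m,r,d):H^*(F_m^n)\to H^*(\CM_{g,n}).
$$
The multiple fibers in (\ref{div}) have $r=m$. The regular ones have $m=1$ and $r=n_i+1$.

Several cases have been computed. For $g=1$, $n=0$ and $r=m$ the local invariant is the number
\begin{equation}\label{lee}
\frac1d\left(\sigma_1(d)-m\,\sigma_1\Big(\frac dm\Big)\right),
\end{equation}
where $\sigma_j(d)=\sum_{a|d}a^j$ and $\sigma_j$ vanishes on non-integers. This is due to Lee and Parker \cite{LP} for $m=2$ and is the main theorem of Lee \cite{L} for $m\geq3$. A double fiber is a spin curve. Its stationary descendants are therefore known for $d\leq 2$ \cite{KL2}, and for larger $d$ they are predicted by the spin GW/Hurwitz correspondence, which \cite{GKLS} proves for the target $\PP^1$. Enriques and bielliptic surfaces are studied in \cite{MP2}, \cite{O} and \cite{Bl}.

In higher genus the closest work is that of Oberdieck and Pixton \cite{OP2}. For surfaces with a section, hence without multiple fibers, they reduce the fiber class theory to the product of $\lambda_{g-1}$ with the GW classes of an elliptic curve. They evaluate this product for even insertions (see also \cite{BSS}). Odd insertions are handled there only after pairing with tautological classes (cf. Conjecture 6.5 of \cite{OP2}). We treat all multiplicities and all insertions, in cohomology.

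To state the result, let $g,n\geq1$. For a nonempty $S\subset[n]=\{1,\dots,n\}$ define a divisor class on $\CM_{g,n}$ by
$$
\Psi_{\{i\}}=\psi_i,\qquad \Psi_S=-\delta_S\quad\mbox{if }|S|\geq2,
$$
where $\delta_S$ is the locus of curves with a rational tail carrying exactly the markings in $S$. Let $E$ be a smooth genus one curve and let $\gamma=\gamma_1\otimes\cdots\otimes\gamma_n\in H^{2s}(E^n)$ with $s\geq1$. Put $\gamma_S=\prod_{i\in S}\gamma_i$ and
\begin{equation}\label{Omega}
\Omega_{g,n}(\gamma)=\frac{2\,(2g)!\ \lambda_g\lambda_{g-1}}{B_{2g}\,(2g+s-2)!}
\sum_{\{S_1,\dots,S_s\}}\pm\Big(\prod_{j=1}^s\int_E\gamma_{S_j}\Big)\sum_{j=1}^s\,\prod_{i\neq j}\Psi_{S_i}.
\end{equation}
Here $B_{2g}$ is the Bernoulli number, the first sum is over the partitions of $[n]$ into $s$ nonempty blocks, and $\pm$ is the Koszul sign of sorting the $\gamma_i$ into blocks. We extend $\Omega_{g,n}$ linearly and let it be zero in degree zero and in odd degrees.

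\begin{mthm}
Let $m,g,n,d\geq1$. The local class of $F_m$ vanishes on insertions of odd total degree, and for every $\gamma\in H^{2s}(F_m^n)$
$$
GW^{loc}_{g,n}(F_m,r,d)(\gamma)\,=\,d^{\,s-1}\left(\sigma_{2g-1}(d)-r\,\sigma_{2g-1}\Big(\frac dm\Big)\right)\Omega_{g,n}(\gamma).
$$
\end{mthm}

The value of $\Omega_{1,1}$ on the point class is $24\lambda_1$, which has degree one. By the divisor equation, (\ref{lee}) is thus the case $g=n=s=1$, $r=m$. Lemma~\ref{desc} evaluates all descendant integrals of $\Omega_{g,n}$.

The theorem has two global consequences. Let $F$ be a regular fiber, and write $q=q^{[F]}$ and $q_k=q^{[F_{m_k}]}$.

\begin{corA}
For $g,n\geq 1$ and $\gamma\in H^{2s}(X^n)$,
\begin{multline*}
\sum_{A\neq0,\ \pi_*A=0}GW_{g,n}(X,A)(\gamma)\,q^A\\
=\,\Omega_{g,n}(\gamma|_{F^n})\sum_{d>0}d^{\,s-1}\sigma_{2g-1}(d)\Big(\sum_{k=1}^l m_k^{-s}q_k^d-(c_\pi+l)\,q^d\Big).
\end{multline*}
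The left side vanishes in genus zero and for $\gamma$ of odd degree. If $p_g>0$, the GW classes with $\pi_*A\ne 0$ vanish.
\end{corA}

\begin{corB}
If $p_g>0$, then $X$ satisfies the Virasoro conjecture in all genera and curve classes, with arbitrary insertions.
\end{corB}

Earlier cases of the Virasoro conjecture include semisimple targets \cite{Gi}, \cite{T}, curves \cite{OkP}, complete intersections \cite{OA} and Enriques surfaces \cite{GWY}.

Section 1 recalls the local classes. Section 2 applies the covering argument of \cite{L} to virtual cycles and reduces the problem to an elliptic curve. For that curve we follow the plan of \cite{OP2}: Section 3 finds the dependence on $d$ by degeneration, and Section 4 identifies the remaining class by the holomorphic anomaly equation. The step that lets the degeneration handle odd insertions is Lemma~\ref{relative}. Section 5 computes descendants and proves Corollary B.

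\section{Local GW Classes}

Chow groups have rational coefficients and cohomology has complex coefficients. On a space of stable maps, $u$ denotes the universal curve, $\rho$ the map to the moduli space of stable curves, and $\E$ the Hodge bundle. We use two standard facts about $\E$.
\begin{itemize}
\item[(H1)] For nonconstant maps to a smooth genus one curve, the pullback of a nonzero 1-form is a nowhere vanishing section of $\E$. Hence $\lambda_g=0$.
\item[(H2)] For curves glued along a graph $\Gamma$, the class $c(\E)$ is the product of the corresponding classes of the vertices. Hence $\lambda_j=0$ for $j>g-b_1(\Gamma)$.
\end{itemize}

Let $\M$ be a moduli stack of stable maps with a perfect obstruction theory, dual to a complex $V_0\to V_1$ of vector bundles. Write $T=V_0-V_1$ and let $\fC\subset V_1$ be the virtual normal cone, so that $[\M]^{vir}=0^!_{V_1}[\fC]$. Let $Z\subset\M$ be closed and let $\kappa$ be a {\em cosection}, that is, a surjection from the obstruction sheaf to $\O$ over $\M\setminus Z$. It need not extend over $Z$. Kiem and Li \cite{KL1} prove that the support of $\fC$ over $\M\setminus Z$ lies in the kernel of $\kappa$, and they construct a class
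$$
[\M]^{loc}\in A_*(Z)
$$
whose image in $A_*(\M)$ is $[\M]^{vir}$. The construction commutes with \'etale pullback. If $\kappa$ is defined and surjective everywhere, then $G=\ker(V_1\to\O)$ is a vector bundle and we put $[\M]^{red}=0_G^![\fC]$.

\begin{lemma}\label{power}
Let $\kappa_0$ be an everywhere surjective cosection, $w$ a regular function on $\M$ and $e\in\Z$. The class localized to $Z=\{w=0\}$ by $\kappa=w^e\kappa_0$ is
$$
[\M]^{loc}=-e\cdot i^![\M]^{red},
$$
where $i^!$ is the Gysin map of $\{0\}\subset\cx$.
\end{lemma}

\begin{proof}
Both sides are sums over the irreducible components $B$ of $\fC$, and each $B$ lies in the kernel $G$ of $\kappa_0$. Suppose that $w$ is not identically zero on $B$. Over the image of $B$ in $\M$, the cosection $\kappa$ is a surjection $V_1\to\O(-e\,\mathrm{div}\,w)$ with kernel $G$. By the definition in Section 2 of \cite{KL1}, $B$ contributes $-e\,\mathrm{div}(w)\cdot0^!_G[B]$, as claimed.

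If $w$ vanishes on $B$, the definition gives $0^!_{V_1}[B]=c_1(V_1/G)\cap0_G^![B]=0$. In this case $i^!0^!_G[B]=0$ as well, because $\{0\}$ has trivial normal bundle.
\end{proof}

\begin{lemma}\label{excess}
Suppose that $\M$ has a second perfect obstruction theory, with tangent class $T'$ and virtual class $[\M]'$, and that $T=T'-W$ for a vector bundle $W$ of rank $e$. Then $[\M]^{vir}=c_e(W)\cap[\M]'$. If $c_e(W)=0$ and the first theory has an everywhere surjective cosection, then $[\M]^{red}=c_{e-1}(W)\cap[\M]'$.
\end{lemma}

\begin{proof}
Put $\zeta=c(V_1)\cap s(\fC)$, where $s(\fC)$ is the Segre class. This is the pushforward of $c(Q)\cap[\PP(\fC\oplus1)]$, where $Q$ is the universal quotient bundle on $\PP(V_1\oplus1)$. So $\zeta$ has no terms below the virtual dimension, and its term in that dimension is $[\M]^{vir}$. Given a surjective cosection, the next term is $[\M]^{red}$, since $c(G)=c(V_1)$.

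By Siebert \cite{S}, $c(V_0)\cap s(\fC)$ is Fulton's canonical class of $\M$, which is independent of the obstruction theory. Therefore $\zeta=c(W)\cap\zeta'$. Both claims follow by comparing the lowest terms.
\end{proof}

Now let $D=F_m$ be one of the curves in (\ref{div}). Choose an affine neighborhood $U$ of $\pi(D)$ such that all other fibers in $X_U=\pi^{-1}(U)$ are regular and $\alpha$ has divisor $(r-1)D$ on $X_U$. Let $\M\subset\CM_{g,n}(X,d[D])$ be the open substack of maps into $X_U$. For $f:\Sigma\to X$ consider
$$
H^1(\Sigma,f^*TX)\to H^1(\Sigma,K_\Sigma)=\cx,\qquad \xi\mapsto\alpha(\xi,df).
$$
By Section 6 of \cite{KL1}, this defines a cosection $\kappa_\alpha$ on the locus of maps that avoid the poles of $\alpha$. It is surjective at each nonconstant map whose image is not contained in the zeros of $\alpha$. We obtain a class
$$
[\M]^{loc}\in A_{g-1+n}\big(\CM_{g,n}(D,d)\big),
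$$
and define $GW^{loc}_{g,n}(D,r,d)(\gamma)=\rho_*(ev^*\gamma\cap[\M]^{loc})$.

If $A\neq0$ and $\pi_*A=0$, every stable map of class $A$ lies in one fiber. Then $\kappa_\alpha$ is defined and surjective unless that fiber occurs in (\ref{div}). Consequently
\begin{equation}\label{sum}
GW_{g,n}(X,A)(\gamma)=\sum GW^{loc}_{g,n}(D,r,d)(\gamma|_{D^n}),
\end{equation}
where the sum is over the curves $D$ in (\ref{div}) and the integers $d$ with $d[D]=A$.

\begin{rem}\label{psi}
A stable map to $D$ contracts all rational components, so for $g,n\geq1$ its domain is stable. The descendant classes $\psi_i$ are therefore pulled back from $\CM_{g,n}$, and the local classes determine all local descendant invariants.
\end{rem}

\section{Local Model}

Shrink $U$ so that it has an \'etale coordinate $\tau$ vanishing only at $\pi(D)$. Let $\tilde U\to U$ be the cover $w^m=\tau$ and let $\tilde X$ be the normalization of $X_U\times_U\tilde U$. Since $\pi^*\tau$ has divisor $mD$, the projection
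$$
\varphi:\tilde X\to X_U
$$
is the \'etale cyclic cover of degree $m$ associated with the torsion line bundle $L=\O(D)$, and $\tilde X\to\tilde U$ is smooth. The normal bundle $L|_D$ has order exactly $m$ (cf. Section III.8 of \cite{BHPV}), so the central fiber $\tilde D=\varphi^{-1}(D)$ is connected. Moreover,
\begin{equation}\label{form}
\varphi^*\alpha=w^{r-1}\alpha_0
\end{equation}
with $\alpha_0$ holomorphic and nowhere zero.

As in \cite{L}, we write $\M=\M^+\sqcup\M^-$, where $\M^-$ consists of the maps that lift to $\tilde X$. A map $f$ lifts if and only if $f^*L$ is trivial. Both parts are open. Indeed, lifting depends only on the image of $H_1(\Sigma,\Z)$, and this image is locally constant in a family of stable maps, because the first homology of a nearby curve surjects onto that of $\Sigma$.

\begin{lemma}\label{cycle}
In $A_*(\CM_{g,n}(D,d))$ we have
$$
[\M]^{loc}=(-1)^{g-1}\lambda_{g-1}\cap\Big([\CM_{g,n}(D,d)]^{vir}-\frac rm\,\varphi_*[\CM_{g,n}(\tilde D,\tfrac dm)]^{vir}\Big),
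$$
where the second term is zero if $m\nmid d$.
\end{lemma}

\begin{proof}
Let $M^\pm=\M^\pm\cap\CM_{g,n}(D,d)$, equipped with the virtual classes of maps to $D$.

For $f\in\M^+$ the bundle $f^*L$ is nontrivial and has degree zero on every component, so $H^0(f^*L)=0$. Hence the section of $L$ that cuts out $D$ pulls back to zero on every family in $\M^+$, and $\M^+=M^+$ as stacks. The two obstruction theories differ by $R^1u_*f^*L$, a vector bundle of rank $g-1$. As $L$ is torsion, Grothendieck-Riemann-Roch gives $\mathrm{ch}(Ru_*f^*L)=\mathrm{ch}(Ru_*\O)$. Thus this bundle has the Chern classes of $\E^\vee$. Here $Z$ is the whole stack, so Lemma~\ref{excess} gives
\begin{equation}\label{plus}
[\M^+]^{loc}=(-1)^{g-1}\lambda_{g-1}\cap[M^+]^{vir}.
\end{equation}

The stack $\M^-$ is empty unless $m|d$. In that case let $\tilde\M=\CM_{g,n}(\tilde X,\frac dm[\tilde D])$. The map $\tilde\M\to\M^-$ is finite \'etale of degree $m$ and respects obstruction theories. By (\ref{form}), the cosection pulls back to $w^{r-1}\kappa_{\alpha_0}$, and $\kappa_{\alpha_0}$ is everywhere surjective.

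Because $\tilde U$ is affine, $\tilde\M$ is also the stack of stable maps to the fibers of $\tilde X\to\tilde U$. As such it has a second obstruction theory, whose virtual class satisfies $i^![\tilde\M]'=[\CM_{g,n}(\tilde D,\frac dm)]^{vir}$. The bundle $T\tilde U$ is trivial, so the tangent sequence of the fibration gives
$$
T-T'=Ru_*\O-\O=-\E^\vee.
$$
Applying (H1) to the relative 1-form $\alpha_0/dw$ shows that $\lambda_g=0$ on $\tilde\M$. Lemmas~\ref{power} and \ref{excess} now yield
$$
[\tilde\M]^{loc}=-(r-1)(-1)^{g-1}\lambda_{g-1}\cap[\CM_{g,n}(\tilde D,\tfrac dm)]^{vir}.
$$
We have $\varphi_*[\tilde\M]^{loc}=m[\M^-]^{loc}$ and $\varphi_*[\CM_{g,n}(\tilde D,\frac dm)]^{vir}=m[M^-]^{vir}$. Adding (\ref{plus}), we find that $[\M]^{loc}$ is the product of $(-1)^{g-1}\lambda_{g-1}$ with
$$
[M^+]^{vir}-(r-1)[M^-]^{vir}=[\CM_{g,n}(D,d)]^{vir}-r[M^-]^{vir},
$$
as required.
\end{proof}

\section{Multiple Covers}

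For an elliptic curve $E$ and $g,n\geq1$, put
$$
\Lambda_{g,d}(\gamma)=(-1)^{g-1}\lambda_{g-1}\cdot\rho_*\big(ev^*\gamma\cap[\CM_{g,n}(E,d)]^{vir}\big).
$$
This section determines how $\Lambda_{g,d}$ depends on $d$. We first use monodromy to trade odd classes for diagonals, an idea taken from \cite{ABPZ}.

Let $\omega_l\in H^2(E^n)$ be the point class of the $l$-th factor and let $\Delta_{ij}$ be the class of the $(i,j)$-diagonal. A {\em monomial} is a class of the form $\Pi$ or $\omega_l\Pi$, where $\Pi$ is a product of classes $\Delta_{ij}$.

\begin{lemma}\label{invariants}
The map $\Lambda_{g,d}$ factors through the projection of $H^*(E^n)$ onto its $SL_2$-invariants, and these are spanned by monomials. In particular, $\Lambda_{g,d}$ vanishes in odd degrees. If $\varphi:\tilde E\to E$ is an isogeny of degree $k$ and $\gamma\in H^{2s}(E^n)$, then $\Lambda_{g,d}(\varphi^*\gamma)=k^s\Lambda_{g,d}(\gamma)$.
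\end{lemma}

\begin{proof}
By deformation invariance, $\Lambda_{g,d}$ is invariant under the monodromy group $SL_2(\Z)$, and hence under its Zariski closure. By the first fundamental theorem of invariant theory, the invariants in $H^*(E^n)=\bigwedge(H^1(E)^{\oplus n})$ are generated by those of degree two, that is, by the $\omega_i$ and $\Delta_{ij}$. The relations $\omega_i^2=0$ and $\omega_i\omega_j=\omega_i\Delta_{ij}$ show that monomials span.

Finally, identify $H^1(\tilde E)$ with $H^1(E)$ by a deformation. Then $\varphi^*$ has determinant $k$ on $H^1$, so it is $\sqrt k$ times an element of $SL_2$.
\end{proof}

Diagonal classes also make sense on spaces of maps to expanded targets. There the target is a family of nodal curves, and the $i$-th marking $x_i$ gives a section $y_i=f\circ x_i$ of its smooth locus. We set
\begin{equation}\label{diag}
\Delta_{ij}=c_1\big(y_i^*\O(y_j)\big).
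\end{equation}

Let $\cR$ be the space of connected genus $h$ relative stable maps to $(\PP^1,0,\infty)$ of degree $a$, totally ramified at markings $x_0$ and $x_\infty$, with further markings indexed by a set $I$. Assume $(h,I)\neq(0,\emptyset)$. On $\CM_{h,I\cup\{0,\infty\}}$, let $DR_h(a)$ be the double ramification cycle with weights $a$ and $-a$ at $x_0$ and $x_\infty$ and weight zero on $I$. Let $\beta_{ij}$ be the sum of the separating boundary divisors with $x_0,x_i$ on one side and $x_j,x_\infty$ on the other.

\begin{lemma}\label{relative}
Let $\Pi$ be a product of $e$ classes $\Delta_{ij}$ with $i,j\in I$, and let $\Pi_\beta$ be the product of the corresponding $\beta_{ij}$. Then $\lambda_h\,\rho_*(\Pi\cap[\cR]^{vir})=0$, and for $l\in I$
$$
\lambda_h\,\rho_*(\omega_l\Pi\cap[\cR]^{vir})=a^{2h+e}\,\lambda_h\,\Pi_\beta\,DR_h(1).
$$
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{key}
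\lambda_h\,\Delta_{ij}=a\,\lambda_h\,\rho^*\beta_{ij}
\end{equation}
as operators on $A_*(\cR)$. By (H2), $\lambda_h$ kills every cycle supported on curves that are not of compact type. It therefore suffices to prove $\Delta_{ij}=a\rho^*\beta_{ij}$ on the compact type locus, which we give its reduced structure.

Let $f$ be a map in this locus. Its target is a chain of rational curves. Every preimage of a node of the chain lies on a path in the domain that runs monotonically from $x_0$ to $x_\infty$. The dual graph is a tree, so there is only one such path. Hence the noncontracted components form a chain $\Sigma_1,\Sigma_2,\dots$, one over each component of the target. Each $\Sigma_\nu$ is totally ramified at a point $p_\nu$ on the side of $x_0$ and at a point $p'_\nu$ on the side of $x_\infty$, so
\begin{equation}\label{torsion}
\O_{\Sigma_\nu}(ap_\nu-ap'_\nu)\cong\O_{\Sigma_\nu}.
\end{equation}
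The remaining components form contracted trees. Let $\Sigma_\mu$ be the component that carries $x_j$, either directly or through one of these trees.

We compare two line bundles on the universal domain curve. The first is $L_1=f^*\O(y_j)$. It restricts to $\O(ap_\mu)$ on $\Sigma_\mu$ and is trivial on all other components.

The second, $L_2$, is the pullback of $\O(\beta_{*j})$ from the universal stable curve, where $*$ denotes the moving point. The divisor $\beta_{*j}$ consists of the section $x_0$ together with, for each node separating $x_0$ from both $x_j$ and $x_\infty$, the side containing $x_0$. So $L_2$ restricts to $\O(p_\nu-p'_\nu)$ on $\Sigma_\nu$ for $\nu<\mu$ and to $\O(p_\mu)$ on $\Sigma_\mu$. It is trivial on all other components.

By (\ref{torsion}), $L_1\otimes L_2^{-a}$ is trivial on each component, and thus on each fiber of compact type. The base is reduced, so this bundle is pulled back from the base. It is trivial along $x_\infty$, which meets neither divisor. Hence it is trivial, and its restriction to $x_i$ gives $\Delta_{ij}=a\rho^*\beta_{ij}$. This proves (\ref{key}).

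It remains to treat $\Pi=1$. The rigidification lemma (Lemma 2 of \cite{MP1}) gives $\rho_*(\omega_l\cap[\cR]^{vir})=DR_h(a)$. By Hain's formula, $DR_h(a)$ is homogeneous of degree $2h$ in $a$ on the compact type locus (\cite{H}; see also \cite{JPPZ}). Thus $\lambda_hDR_h(a)=a^{2h}\lambda_hDR_h(1)$.

By the divisor equation and rigidification, $a\,\rho_*[\cR]^{vir}$ is the pushforward of the cycle $DR_h(a)$ with one more marking of weight zero. That cycle is a pullback under the map forgetting the new marking, so its pushforward vanishes.
\end{proof}

\begin{lemma}\label{mcf}
For $\gamma\in H^{2s}(E^n)$ and $d\geq1$,
$$
\Lambda_{g,d}(\gamma)=d^{\,s-1}\sigma_{2g-1}(d)\,\Lambda_{g,1}(\gamma).
$$
Both sides vanish if $s=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{invariants} we may take $\gamma$ to be a monomial. Fix a surjection $\xi:H_1(E,\Z)\to\Z$. The {\em index} of a stable map $f:\Sigma\to E$ is the index of $\xi f_*H_1(\Sigma,\Z)$ in $\Z$. As in Section 2, it is locally constant. Let $P_a(\gamma)$ be the contribution to $\Lambda_{g,a}(\gamma)$ of the maps of index one. All pairs $(E,\xi)$ are deformation equivalent, so $P_a(\gamma)$ depends only on $g$, $a$ and the monomial.

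Let $E_k\to E$ be the cyclic cover defined by $\xi$ mod $k$. A map has index $k$ exactly when it lifts to a map of index one into $(E_k,\xi/k)$, and it then has $k$ lifts. The pullback of $\gamma$ is $k^s$ times the same monomial on $E_k^n$. Therefore
\begin{equation}\label{index}
\Lambda_{g,d}(\gamma)=\sum_{ak=d}k^{s-1}P_a(\gamma).
\end{equation}

To compute $P_a$, take a family $Y\to B$ of elliptic curves with smooth total space and a zero section, whose central fiber $Y_0=Y_1\cup Y_2$ is a cycle of two rational curves. Let the zero section meet $Y_1$. On J.~Li's space of stable maps to the expansions of this family \cite{Li}, the class $\omega_l$ extends by means of the zero section and $\Delta_{ij}$ extends by (\ref{diag}). Over a small disk, $H_1(Y,\Z)=H_1(Y_0,\Z)=\Z$. This defines $\xi$ on the smooth fibers and extends the index to a locally constant function on the whole space. So we may compute $P_a(\gamma)$ from the maps of index one to the central fiber.

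The cycle form of the degeneration formula \cite{Li} writes the virtual class of the central fiber as a sum over connected bipartite graphs $\Gamma$. The vertices are the connected components of the parts of the domain over $Y_1$ and $Y_2$. The edges lie over the two nodes of $Y_0$ and are weighted by contact orders. The term of $\Gamma$ is the pushforward of the product of the relative virtual classes for $Y_1$ and $Y_2$, multiplied by the product of the weights and divided by $|\mathrm{Aut}\,\Gamma|$.

Every vertex has an edge over each of the two nodes, so $b_1(\Gamma)\geq1$. By (H2), $\lambda_{g-1}$ kills the terms with $b_1(\Gamma)\geq2$. The remaining graphs are cycles with $2k$ vertices that wind $k$ times around $Y_0$, and their maps have index $k$.

Hence the graphs contributing to $P_a$ have two vertices, of genera $h_1+h_2=g-1$ and with marking sets $I_1\sqcup I_2=[n]$, joined by two edges of weight $a$. They have no automorphisms. On such a term $\lambda_{g-1}=\lambda_{h_1}\lambda_{h_2}$, the class $\Delta_{ij}$ vanishes if $i$ and $j$ lie on different vertices, and $\omega_l$ vanishes if $l\in I_2$.

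The second vertex thus carries only diagonal classes. By Lemma~\ref{relative} it contributes zero unless $(h_2,I_2)=(0,\emptyset)$. In that case it is the totally ramified rational cover and contributes $1/a$. Applying Lemma~\ref{relative} to the first vertex gives $P_a(\Pi)=0$ and
$$
P_a(\omega_l\Pi)=(-1)^{g-1}\,a^2\cdot\frac1a\cdot a^{2(g-1)+s-1}\,\iota_*\big(\lambda_{g-1}\,\Pi_\beta\,DR_{g-1}(1)\big),
$$
where $\iota:\CM_{g-1,n+2}\to\CM_{g,n}$ is the gluing map. In both cases $P_a(\gamma)=a^{2g-2+s}P_1(\gamma)$. Substituting this into (\ref{index}) proves the lemma.
\end{proof}

\section{Calculation}

It remains to identify $\Lambda_{g,1}$. For a nonempty $S\subset[n]$ let
$$
\partial_S\gamma=\pm\Big(\int_E\gamma_S\Big)\,\gamma'\ \in H^{*}(E^n),
$$
where $\gamma'$ is obtained from $\gamma$ by replacing the factors in $S$ by $1$, and $\pm$ is the Koszul sign of moving those factors to the front. These operators lower degree by two. They commute for disjoint sets, and $\partial_T\partial_S=0$ if $T\subset S$.

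Let $G_{2g}=-\frac{B_{2g}}{4g}+\sum_{d>0}\sigma_{2g-1}(d)q^d$ and $\theta=q\frac d{dq}$. In the ring $\cx[G_2,G_4,G_6]$ of quasimodular forms, $[\frac d{dG_2},\theta]$ acts on forms of weight $k$ by $-2k$. For $s\geq2$ it follows that
\begin{equation}\label{sl2}
\frac d{dG_2}\,\theta^{s-1}G_{2g}=-2(s-1)(2g+s-2)\,\theta^{s-2}G_{2g}.
\end{equation}

For $2g-2+n>0$ and $\gamma\in H^{2s}(E^n)$, put
$$
\cC_g(\gamma)=\sum_{d\geq0}\rho_*\big(ev^*\gamma\cap[\CM_{g,n}(E,d)]^{vir}\big)\,q^d.
$$
Oberdieck and Pixton \cite{OP1} prove that this series is quasimodular of weight $2g-2+2s$ and satisfies the holomorphic anomaly equation
\begin{align}\label{hae}
\frac d{dG_2}\cC_g(\gamma)=\ &\iota_*\cC_{g-1}(\gamma,1,1)
+\sum\pm j_*\Big(\cC_{g_1}\big((\gamma_i)_{i\in S_1},1\big)\times\cC_{g_2}\big((\gamma_i)_{i\in S_2},1\big)\Big)\notag\\
&-2\sum_{i=1}^n\psi_i\,\cC_g(\partial_{\{i\}}\gamma).
\end{align}
The middle sum is over the ordered stable splittings $g=g_1+g_2$, $[n]=S_1\sqcup S_2$, and $j$ is the gluing map.

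\begin{lemma}\label{degree1}
$\Lambda_{g,1}=\Omega_{g,n}$.
\end{lemma}

\begin{proof}
Both maps vanish in degree zero and in odd degrees, so let $\gamma\in H^{2s}(E^n)$ with $s\geq1$. We claim that
\begin{equation}\label{eis}
(-1)^{g-1}\lambda_{g-1}\,\cC_g(\gamma)=\Lambda_{g,1}(\gamma)\,\theta^{s-1}G_{2g}.
\end{equation}
By Lemma~\ref{mcf} the two sides differ by a constant. They have the same positive weight, so the constant is zero.

The virtual class in degree zero is $(-1)^g\lambda_g\cap[\CM_{g,n}\times E]$. For $s=1$, the constant term of (\ref{eis}) therefore gives
$$
\Lambda_{g,1}(\gamma)=\frac{4g}{B_{2g}}\,\lambda_g\lambda_{g-1}\int_E\gamma_{[n]}=\Omega_{g,n}(\gamma).
$$

Let $s\geq2$ and multiply (\ref{hae}) by $\lambda_{g-1}$. For $h\geq1$ we have $\lambda_h\cC_h=0$, by (H1) in positive degree and by $\lambda_h^2=0$ in degree zero. Also, $\cC_0$ is the integral over $E$ of the product of its arguments. So the first term vanishes, as do the splittings with $g_1,g_2>0$. A rational tail with markings $S$ occurs twice, and each occurrence contributes $\delta_S\,\cC_g(\partial_S\gamma)$ to (\ref{hae}). Using (\ref{sl2}) and (\ref{eis}), we obtain
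\begin{equation}\label{rec}
(s-1)(2g+s-2)\,\Lambda_{g,1}(\gamma)=\sum_{S\neq\emptyset}\Psi_S\,\Lambda_{g,1}(\partial_S\gamma).
\end{equation}

We check that $\Omega_{g,n}$ satisfies the same recursion. Put
$$
Q_s(\gamma)=\sum\Psi_{S_1}\cdots\Psi_{S_{s-1}}\ \partial_{[n]}\partial_{S_1}\cdots\partial_{S_{s-1}}\gamma,
$$
where the sum is over ordered tuples of disjoint nonempty subsets of $[n]$. Then (\ref{Omega}) reads
$$
\Omega_{g,n}(\gamma)=\frac{2\,(2g)!\ \lambda_g\lambda_{g-1}}{B_{2g}\,(2g+s-2)!\,(s-1)!}\,Q_s(\gamma),
$$
so we need $\sum_S\Psi_SQ_{s-1}(\partial_S\gamma)=Q_s(\gamma)$.

The terms on the left in which $S$ is disjoint from $S_1,\dots,S_{s-2}$ add up to $Q_s(\gamma)$. Suppose instead that $S$ meets $T=S_i$. If $T\subset S$, the term vanishes because $\partial_T\partial_S=0$. If neither set contains the other, it vanishes because $\delta_S\delta_T=0$ in positive genus. The remaining terms have $S\subsetneq S_i$ for a unique $i$, and they cancel by the identity
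$$
\delta_T\sum_{\emptyset\neq S\subsetneq T}\Psi_S\otimes\partial_T\partial_S\gamma=0.
$$
To see this identity, note that $\Psi_S$ restricts on $\delta_T$ to the class $\Psi_S$ of the factor $\CM_{0,T\cup\{*\}}$. The resulting sum on that factor is $-\frac12$ times the right side of (\ref{hae}) for $\cC_0((\gamma_i)_{i\in T},1)$. It is zero because this series is constant. The lemma now follows from (\ref{rec}) by induction on $s$.
\end{proof}

\noindent{\bf Proof of the Main Theorem.}
Lemmas~\ref{cycle} and \ref{invariants} give the vanishing in odd degrees, and for $\gamma\in H^{2s}(F_m^n)$ they give
$$
GW^{loc}_{g,n}(F_m,r,d)(\gamma)=\Lambda_{g,d}(\gamma)-r\,m^{s-1}\Lambda_{g,d/m}(\gamma).
$$
By Lemmas~\ref{mcf} and \ref{degree1}, the right side is
$$
\Big(d^{\,s-1}\sigma_{2g-1}(d)-r\,m^{s-1}\big(\tfrac dm\big)^{s-1}\sigma_{2g-1}\big(\tfrac dm\big)\Big)\,\Omega_{g,n}(\gamma),
$$
which is the stated formula. \qed

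\bigskip
\noindent{\bf Proof of Corollary A.}
Apply the Main Theorem to each term of (\ref{sum}). Since $[F]=m_k[F_{m_k}]$ and (\ref{Omega}) contains $s$ integrals, we have $\Omega_{g,n}(\gamma|_{F_{m_k}^n})=m_k^{-s}\,\Omega_{g,n}(\gamma|_{F^n})$. So $F_{m_k}$ contributes $m_k^{-s}q_k^d-q^d$ to the last bracket of the formula, while $F^i$ contributes $-n_iq^d$. In genus zero the spaces $\CM_{0,n}(D,d)$ are empty.

If $p_g>0$, take a nonzero holomorphic 2-form. Its zeros lie in fibers. Hence its cosection is everywhere surjective when $\pi_*A\neq0$, and the virtual class vanishes. \qed

\begin{rem}\label{deform}
A minimal properly elliptic surface with $p_g>0$ can be deformed so that its multiple fibers have smooth reductions (cf. Proposition 6.1 of \cite{LP} and Chapter I of \cite{FM}). By Kodaira's theorem, a further small deformation makes it projective. The formula in Corollary A involves only $c_\pi$, the $m_k$, the cup product and the homology classes of the fibers. By deformation invariance it holds for all such surfaces. So does Corollary B, whose proof uses the multiple fibers only through Corollary A.
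\end{rem}

\section{Descendants and Virasoro Constraints}

Choose a basis $1,\bar\eta,\eta,\omega$ of $H^*(E)$ such that $\bar\eta\in H^{0,1}$, $\eta\in H^{1,0}$ and $\omega=\bar\eta\eta$ is the point class. Write
$$
\langle\tau_{k_1}(\gamma_1)\cdots\tau_{k_n}(\gamma_n)\rangle_g=\int_{\CM_{g,n}}\psi_1^{k_1}\cdots\psi_n^{k_n}\,\Omega_{g,n}(\gamma),\qquad\langle\ \rangle_g=\delta_{g,1}.
$$
By Lemma~\ref{degree1} these are the degree one descendants of $E$ with the class $(-1)^{g-1}\lambda_{g-1}$ inserted. Forgetting a marking therefore gives, for every $a\in H^*(E)$,
\begin{equation}\label{string}
\Big\langle\tau_0(a)\prod_i\tau_{k_i}(\gamma_i)\Big\rangle_g=\Big(\int_Ea\Big)\Big\langle\prod_i\tau_{k_i}(\gamma_i)\Big\rangle_g+\sum_i\pm\big\langle\cdots\tau_{k_i-1}(a\gamma_i)\cdots\big\rangle_g,
\end{equation}
with Koszul signs and $\tau_{-1}=0$. It is thus enough to compute the case where all $k_i\geq1$.

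\begin{lemma}\label{desc}
Let $k_i\geq1$ and let $\gamma_i\in H^{p_i,*}(E)$ be basis elements. Put $s=\sum p_i$ and $v_i=2k_i+2p_i-1$. The descendant vanishes unless $\sum v_i=2g+n-2$, and in that case
$$
\langle\tau_{k_1}(\gamma_1)\cdots\tau_{k_n}(\gamma_n)\rangle_g=\Big(-\frac14\Big)^{g-1}\frac{(2g+n-3)!}{(2g+s-2)!}\cdot\frac{N}{v_1!!\cdots v_n!!}.
$$
Here $N=\sum_{\gamma_i=\omega}v_i$ if there are no odd insertions. If the odd insertions are exactly $\gamma_i=\bar\eta$ and $\gamma_j=\eta$, then $N=v_j$ for $i<j$ and $N=-v_j$ for $i>j$. In all other cases $N=0$.
\end{lemma}

\begin{proof}
The class (\ref{Omega}) vanishes unless $\eta$ and $\bar\eta$ occur equally often. In that case $\gamma$ has degree $2s$, and $\sum v_i=2g+n-2$ is the dimension constraint. We have $\delta_S\prod_{i\in S}\psi_i=0$ for dimension reasons. So only those terms of (\ref{Omega}) survive in which the $s-1$ blocks carrying a factor $\Psi$ are singletons with insertion $\omega$. Each is evaluated by Faber's socle formula (\cite{GP}, \cite{Gi}; see also \cite{BSS}),
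$$
\int_{\CM_{g,n}}\lambda_g\lambda_{g-1}\prod_i\psi_i^{d_i}=\frac{(-1)^{g-1}B_{2g}\,(2g+n-3)!}{2^{2g-1}\,(2g)!\,\prod_i(2d_i-1)!!},
$$
which holds for $d_i\geq1$ with $\sum d_i=g+n-2$. Summing these terms gives the result.
\end{proof}

Let $t=\sum_{j\geq0}t_jz^j$, where $t_j$ is a general element of $H^*(E)$ or of $H^*(X)$. Odd classes are given odd coefficients, so that all such elements are even. Using the cup product, define
\begin{equation}\label{J}
J(t)=t(z)-z+\sum_{n\geq2}\frac1{n!}\int_{\CM_{0,n+1}}\frac{t(\psi_1)\cdots t(\psi_n)}{-z-\psi_{n+1}}.
\end{equation}
Let $p$ act on $H^{p,*}$ by the scalar $p$, and for $k\geq-1$ put
$$
\ell_k=z^{-1}\Big(z^2\frac d{dz}+\big(p-\tfrac12\big)z+c_1\Big)^{k+1}.
$$
The shift $\frac12$ is the one appropriate to a surface. We use the same formula on $H^*(E)$, with $c_1=0$.

For an element $b$, let $V_k^b$ be the vector field with $V_k^b\,t=[b\,\ell_kJ]_+$, where $[\ ]_+$ keeps the nonnegative powers of $z$. Write $V_k=V_k^1$. For $E$, let $\Phi_g(t)=\sum_n\frac1{n!}\langle t(\psi)^n\rangle_g$, and let $\Phi_{g,s}$ be the part of $\Phi_g$ with $\sum p_i=s$.

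\begin{lemma}\label{linear}
$V_k\Phi_{g,s}=0$ for all $k\geq-1$, $g\geq1$ and $s\geq 0$.
\end{lemma}

\begin{proof}
The field $V_k$ commutes with the rescaling of $H^{1,*}(E)$, so it preserves $s$. It suffices to show that $V_k^b\Phi_g=0$ for all $b\in H^{0,*}(E)$, and we do so by induction on $k$. The fields with $b=\bar\eta$ play the role of the odd operators in \cite{OkP}.

Equation (\ref{string}) says that $(V_{-1}^a+\int_Ea)\Phi_g=0$ for all $a$, which settles $k=-1$. The string equation on $\CM_{0,n+1}$ gives $V^a_{-1}J=az^{-1}J$. Hence
$$
[V_k^b,V_{-1}^a]\,t=\big[b\,(az^{-1}\ell_k-\ell_k\,az^{-1})J\big]_+ .
$$
For $\gamma\in H^{p,*}(E)$ we have $\ell_k(\gamma z^j)=\prod_{i=0}^k(j+p-\frac12+i)\,\gamma z^{j+k}$. It follows that the commutator is $(k+1)V_{k-1}^{ab}$ for $a\in H^{0,*}$ and zero for $a\in H^{1,*}$.

By the induction hypothesis, $V_k^b\Phi_g$ is then annihilated by every $V_{-1}^a+\int_Ea$. So each of its coefficients containing $\tau_0$ is a combination of coefficients with fewer insertions, and we only need to prove that it vanishes at $t_0=0$.

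There $J=t-z$. In the notation of Lemma~\ref{desc},
$$
2^{k+1}\ell_k\big(v_i!!\,\gamma_iz^{k_i}\big)=v_i\,(v_i+2k)!!\,\gamma_iz^{k_i+k}.
$$
The constant term $\langle\tau_{k+1}(b)\rangle_g$ is zero. For $n\geq1$, Lemma~\ref{desc} turns the required identity into
\begin{equation}\label{check}
\Big(2k+\sum_iv_i\Big)\,N\Big(\tau_{k+1}(b)\prod_i\tau_{k_i}(\gamma_i)\Big)=\sum_i\pm\,v_i\,N\big(\cdots\tau_{k_i+k}(b\gamma_i)\cdots\big),
\end{equation}
where we have used the dimension constraint $2k+\sum v_i=2g+n-2$.

Let $b=1$. Then $N=\sum c_iv_i$ with coefficients $c_i$ depending only on the classes, and inserting $\tau_{k+1}(1)$ does not change $N$. The right side of (\ref{check}) is $\sum v_i(N+2kc_i)=(2k+\sum v_i)N$, as required.

Let $b=\bar\eta$. Both sides vanish unless $\eta$ occurs once more than $\bar\eta$ among the $\gamma_i$. This leaves three cases.
\begin{itemize}
\item The only odd class is $\gamma_1=\eta$. The right side is
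$$
\sum_{\gamma_i=1}v_iv_1+v_1\Big(v_1+2k+\sum_{\gamma_i=\omega}v_i\Big)=\Big(2k+\sum_iv_i\Big)v_1,
$$
which is the left side.
\item The odd classes are $\gamma_1=\gamma_2=\eta$ and $\gamma_3=\bar\eta$. The left side is zero and the right side is $-v_1v_2+v_2v_1=0$.
\item There are five or more odd classes. Every term has at least four odd insertions and vanishes. \qedhere
\end{itemize}
\end{proof}

Let $\cF=\sum_g\hbar^{g-1}\cF_g$ be the descendant potential of $X$. The Virasoro conjecture of Eguchi, Hori, Xiong and Katz states that
$$
Z_k:=e^{-\cF}L_ke^{\cF}=0\qquad(k\geq-1),
$$
where $L_k$ is the quantization of $\ell_k$, with a constant added for $k=0$ (cf. \cite{Ge}, \cite{Gi}). We need the following standard facts (cf. \cite{Ge}).
\begin{itemize}
\item $Z_{-1}=Z_0=0$, and $[L_{-1},L_k]$ is a multiple of $L_{k-1}$.
\item The coefficient of $\hbar^{-1}$ in $Z_k$ vanishes.
\item The second order part of $L_k$ is $\hbar\,\square_k$. Here $\square_k$ has constant coefficients, which are combinations of the Hodge-K\"unneth components of the classes $(c_1^i\otimes1)[\Delta_X]$, where $\Delta_X\subset X\times X$ is the diagonal.
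\end{itemize}

\noindent{\bf Proof of Corollary B.}
By Corollary A and Remark~\ref{psi}, only constant maps contribute to $\cF_0$. Hence the negative part of (\ref{J}) is $\sum_j(-z)^{-j-1}\nabla_{t_j}\cF_0$. Put $\cG=\cF-\hbar^{-1}\cF_0$. Expanding $L_ke^{\cF}$ and dropping the vanishing coefficient of $\hbar^{-1}$ gives, for $k\geq1$,
\begin{equation}\label{Zk}
Z_k=\square_k\cF_0+V_k\cG+\hbar\,e^{-\cG}\square_ke^{\cG}.
\end{equation}

The class $c_1(X)$ is a rational multiple of $[F]$, so $c_1^2=0$. The virtual class of constant maps of genus $g\geq1$ is therefore $\delta_{g,1}c_2-c_1\lambda_g\lambda_{g-1}$ on $\CM_{g,n}\times X$ (cf. \cite{GP}). The second term contributes a multiple of $\Phi_{g,1}(t|_F)$ to $\cF_g$. The first contributes a function $\cG_0$ of the $H^0$-components $t_j^0$ of the $t_j$. By Corollary A and Remark~\ref{psi}, it follows that $\cG-\cG_0$ is, up to a constant, a linear combination of the functions $\Phi_{g,s}(t|_F)$.

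Restriction to $F$ preserves products and Hodge types and kills $c_1$. It therefore carries the field $V_k$ of $X$ to that of $F$, and Lemma~\ref{linear} gives $V_k\cG=V_k\cG_0$. Each component of $(c_1^i\otimes1)[\Delta_X]$ has degree at least four and restricts to zero on $F\times F$, because $F\cdot F=0$. As $\cG$ depends only on $t|_F$, the last term of (\ref{Zk}) vanishes. We are left with
$$
Z_k=\square_k\cF_0+V_k\cG_0.
$$

Both terms depend only on the variables $t_j^0$. For the first, this is because the two classes inserted by $\square_k$ already have total degree at least four. Counting dimensions on $\CM_{0,n}$ and $\CM_{1,n}$ shows that each monomial $t^0_{j_1}\cdots t^0_{j_n}$ in $Z_k$ satisfies $\sum(j_i-1)=-k$. Hence $Z_k$ vanishes at $t_0^0=0$.

Assume inductively that $Z_{k-1}=0$. Then $L_{-1}L_ke^{\cF}=0$, that is, $V_{-1}Z_k=0$. As in \cite{GP}, a solution of this equation is determined by its restriction to $t_0^0=0$. So $Z_k=0$. \qed

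\begin{rem}
The stationary invariants of a multiple fiber have a product form. Put $c_k=(-\frac14)^k/(2k+1)!!$. Lemma~\ref{desc} and (\ref{string}) give $\langle\prod\tau_{k_i}(\omega)\rangle_g=\prod c_{k_i}$ when $\sum k_i=g-1$. Take $r=m$, and form the generating series of the stationary local invariants of $F_m$ in all genera, with a variable $y_k$ for $\tau_k(\omega)$ and with $q$ now recording the degree over $F_m$. By the Main Theorem, its exponential is
$$
\prod_{a\geq1}\big(1+x_a+\cdots+x_a^{m-1}\big),\qquad x_a=q^a\exp\Big(\sum_{k\geq0}c_k\,a^{2k+1}y_k\Big).
$$
The disconnected invariants are thus sums over partitions in which no part occurs $m$ or more times. For $m=2$ these are the strict partitions of spin Hurwitz theory. The coefficients of $q$ and $q^2$ then recover, for an even spin curve of genus one, the formulas conjectured in \cite{MP2} and proved in \cite{KL2}.
\end{rem}

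\end{document}
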